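\documentclass[reqno,oneside,12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmAA}{Theorem A'}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\def\C{\mathbf{C}}
\def\Z{\mathbf{Z}}
\def\bfk{{\mathbf{k}}}
\def\bfe{{\mathbf{e}}}
\def\P{\mathbb{P}}
\def\bbA{\mathbb{A}}
\def\Hyp{\mathbb{H}}
\def\Cr{\mathsf{Cr}}
\def\Aut{\mathsf{Aut}}
\def\Aff{\mathsf{Aff}}
\def\El{\mathsf{El}}
\def\Tri{\mathsf{S}}
\def\PGL{\mathsf{PGL}}
\def\SL{\mathsf{SL}}
\def\Ax{\mathsf{Ax}}
\def\dist{\mathsf{dist}}
\def\calR{\mathcal{R}}
\def\calP{\mathcal{P}}
\def\calL{\mathcal{L}}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}

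\numberwithin{equation}{section}

\begin{document}

\title[Normal generation in the Cremona group]{Normal generation in the Cremona group is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bfk$ be an algebraically closed field. We prove that no algorithm decides whether a given
birational transformation of the plane generates a proper normal subgroup of $\Cr_2(\bfk)$.
In characteristic $0$, the problem is already undecidable along a one-parameter family of
bounded degree. We also determine which finitely generated groups embed in a quotient of
$\Cr_2(\bfk)$ by one relation, and we show that every group of cardinality at most $|\bfk|$
embeds in a simple quotient of $\Cr_2(\bfk)$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\bfk$ is an algebraically closed field and $\Cr_2(\bfk)$ is the {\bf Cremona group},
the group of birational self-maps of $\P^2_\bfk$. The {\bf degree} $\deg(f)$ of such a map is
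the degree of the pull-back of a line. We write $\nc{f}$ for the normal closure of $f$, and
we say that $f$ {\bf generates a proper normal subgroup} when $\nc{f}\neq \Cr_2(\bfk)$.

Which transformations have this property? Linear and Jonqui\`eres transformations other than the identity do
not \cite{Giz}. Cantat and Lamy found the first non-trivial examples \cite{CL}, and Lonjou
obtained examples over every field \cite{Lon}. Long random products are examples too
\cite{MT}. Building on work of Shepherd-Barron \cite{SB}, Cantat, Guirardel and Lonjou then
answered the question \emph{up to taking powers} \cite{CGL}: in characteristic $0$, an element
of infinite order has a non-trivial power generating a proper normal subgroup exactly when it
is a Halphen twist, or is loxodromic and not conjugate to a monomial map. They also showed that
the exponent cannot be chosen uniformly. This leaves the question for $f$ itself. Our main
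theorem says that it has no effective answer, even in bounded degree.

\begin{thmA}
Assume that $\bfk$ has characteristic $0$, and let $\calR\subset\Z$ be any recursively
enumerable set. There is an algebraic family $(f_t)_{t\in\bfk^*}$ of elements of $\Cr_2(\bfk)$,
of bounded degree and defined over a cyclotomic field, such that
\[
\nc{f_t}=\Cr_2(\bfk)\quad\Longleftrightarrow\quad t=2^\ell \text{ for some } \ell\in\calR .
\]
In particular, there are an integer $d$ and a number field $F$ for which no algorithm decides
whether an element of $\Cr_2(F)$ of degree $\leq d$ generates a proper normal subgroup of
$\Cr_2(\bfk)$.
\end{thmA}

Every $f_t$ has a power that generates a proper normal subgroup (Remark~\ref{rem:power}). So
the least exponent in the theorem of \cite{CGL} is not computable. Undecidability persists in
all characteristics: see Theorem~A' in Section~\ref{par:charp}.

Finitely generated subgroups of $\Cr_2(\bfk)$ have a solvable word problem \cite{Cor}.
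One relation is enough to destroy this property, and in fact to produce everything that
recursion theory allows.

\begin{thmB}
There is an element $f\in\Cr_2(\bfk)$ such that $\Cr_2(\bfk)/\nc{f}$ contains a copy of every
finitely generated, recursively presented group. Conversely, for every $g\in\Cr_2(\bfk)$, the
finitely generated subgroups of $\Cr_2(\bfk)/\nc{g}$ are recursively presented.
\end{thmB}

By the work of Dahmani, Guirardel and Osin \cite{DGO}, every \emph{countable} group embeds in
a quotient of $\Cr_2(\bfk)$. Our method reaches the cardinality of the Cremona group itself.

\begin{thmC}
Every group of cardinality at most $|\bfk|$ embeds in a simple quotient of $\Cr_2(\bfk)$.
The group $\Cr_2(\bfk)$ has $2^{|\bfk|}$ maximal normal subgroups.
\end{thmC}

For comparison, every group of cardinality at most $|\C|$ is a quotient of $\Cr_n(\C)$ when
$n\geq 4$ \cite{BSY}; in dimension $2$, all non-trivial quotients contain $\PGL_3(\bfk)$.

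The results of \cite{DGO} allow one to impose relations on a well chosen free subgroup of
$\Cr_2(\bfk)$. This cannot give Theorem~A, because the word problem of a one-relator quotient of
a free group is solvable, by the theorem of Magnus. We replace free groups by groups that
contain the diagonal torus
\[
T=\{(x,y)\mapsto(\alpha x,\beta y)\; ;\; \alpha,\beta\in\bfk^*\}.
\]
Let $N\geq 3$ be an integer which is invertible in $\bfk$. A {\bf torus extension} of level $N$
is a multiple HNN extension
\begin{equation}\label{eq:H}
H=\langle\, T,\ S\ \mid\ s\,\kappa_s\, s^{-1}=\kappa'_s\ \ (s\in S)\,\rangle,
\end{equation}
where $S$ is a finite set of stable letters and the $\kappa_s$, $\kappa_s'$ are elements of $T$
of order $N$.

\begin{thmD}
Let $H$ be a torus extension. There is a homomorphism $\iota\colon H\to\Cr_2(\bfk)$, equal to the
identity on $T$ and sending the stable letters to maps defined over the prime field, with the
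following property. For every normal subgroup $M$ of $H$ with $M\cap T=\{1\}$, the induced
homomorphism $H/M\to\Cr_2(\bfk)/\nc{\iota(M)}$ is injective.
\end{thmD}

The second ingredient is algebraic. In a suitable torus extension, a single relation splits into one
relation for each prime factor of $N$. These relations are of a restricted form, but we show that
they can simulate any finitely presented group. A point of $T$ then serves as the input of the
computation, and this is why the degree stays bounded.

Section~\ref{par:henon} studies a family of H\'enon maps, Section~\ref{par:relation} contains the
algebraic construction, and Section~\ref{par:ggt} proves Theorem~D. Theorems~A, B and C are deduced in
Section~\ref{par:conclusion}.

\section{H\'enon maps and the hyperbolic space}\label{par:henon}

\subsection{Two classical facts}
The group $\Cr_2(\bfk)$ acts by isometries on a real hyperbolic space $\Hyp_\infty$ of infinite
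dimension (see \cite{CL, CGL}). The class $\bfe_0$ of a line is a point of $\Hyp_\infty$, and
\[
\cosh\dist(\bfe_0,f\bfe_0)=\deg(f).
\]
In particular $T$ fixes $\bfe_0$. If the dynamical degree $\lambda(f)=\lim\deg(f^j)^{1/j}$ is larger
than $1$, then $f$ translates a unique geodesic line $\Ax(f)$, by the length $\log\lambda(f)$.

\begin{lem}[see \cite{Giz} and {\cite[Lemma 3.1]{CGL}}]\label{lem:linear}
A normal subgroup of $\Cr_2(\bfk)$ that contains a non-trivial element of $\PGL_3(\bfk)$ is
equal to $\Cr_2(\bfk)$.
\end{lem}

\begin{proof}
It contains the simple group $\PGL_3(\bfk)$. The involutions $(1/x,y)$ and $(x,1/y)$ are conjugate
to linear maps, because every automorphism of $\P^1_\bfk$ has a fixed point. Their product is the
standard quadratic involution, and the Noether--Castelnuovo theorem concludes the proof.
\end{proof}

\subsection{A family of H\'enon maps}
Fix an integer $N\geq 3$, invertible in $\bfk$, and a primitive $N$-th root of unity $\zeta$. Set
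$\omega(x,y)=(\zeta x,\zeta y)$ and $K=\langle\omega\rangle$. For every prime $\delta\equiv 1 \bmod N$,
distinct from the characteristic, define
\[
P_\delta(y)=y^\delta+y^{\delta-N},\qquad g_\delta(x,y)=(y,\,x+P_\delta(y)).
\]
There are infinitely many such primes, and $g_\delta$ commutes with $\omega$. We call a map
{\bf admissible} if it is of the form $h=g_{\delta_1}g_{\delta_2}g_{\delta_3}$ for three distinct
primes $\delta_i$.

Recall that $\Aut(\bbA^2_\bfk)$ is the amalgamated product of the affine group $\Aff$ and of the
group $\El$ of maps $(\alpha x+P(y),\beta y+\gamma)$, over their intersection $\Tri$. The degree of
a reduced word is the product of the degrees of its factors (\cite[Theorem 2.1]{FM}; the proof is
valid over any field, see \cite[\S 3.3.1]{CGL}). Hence $\lambda(h)=\delta_1\delta_2\delta_3$.
Let $E(h)\subset\Cr_2(\bfk)$ be the stabilizer of the line $\Ax(h)$.

\begin{lem}\label{lem:stab}
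If $h$ is admissible, then $E(h)=\langle h\rangle\times K$.
\end{lem}

\begin{proof}
Only the inclusion of $E(h)$ in $\langle h\rangle\times K$ needs a proof. Let $g\in E(h)$. Since
$g$ acts isometrically on $\Ax(h)$, there are a sign $\epsilon$ and a constant $\Delta$ such that
\begin{equation}\label{eq:bounded}
\deg(h^{-\epsilon j}gh^j)\leq\Delta\quad\text{for all } j\in\Z.
\end{equation}

\emph{Step 1: $g$ is an automorphism of $\bbA^2_\bfk$.} Let $C\subset\bbA^2_\bfk$ be an irreducible
curve. Choose a branch of $C$ at infinity, and let $(\mu,\nu)$ be the orders of the poles of $(x,y)$
along it. If $\nu\geq\mu$, then $\nu>0$ and $g_\delta$ changes these orders into $(\nu,\delta\nu)$.
If $\mu\geq\nu$, then $g_\delta^{-1}$ changes them into $(\delta\mu,\mu)$. By induction, the degrees
of the curves $h^j(C)$, $j\in\Z$, are unbounded.

Identify the irreducible curves of $\bbA^2_\bfk$ with a set $\mathcal C$ of divisorial valuations.
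This set is $h$-invariant. If $g(C)\notin\mathcal C$, then $h^{-\epsilon j}gh^j$ sends $h^{-j}(C)$
outside $\mathcal C$: it contracts this curve or maps it to the line at infinity. In both cases
$h^{-j}(C)$ is a component of the pull-back of a line, so its degree is at most $\Delta$, for every
$j$. This is a contradiction. Thus $g(\mathcal C)\subset\mathcal C$, and the coordinates of $g$ have
no pole in $\bbA^2_\bfk$. The same argument applies to $g^{-1}$.

\emph{Step 2: the action on the tree.} The edges of the Bass--Serre tree of $\Aut(\bbA^2_\bfk)$ are
the cosets $f\Tri$, and the distance from $\Tri$ to $f\Tri$ is bounded in terms of $\deg(f)$. So
\eqref{eq:bounded} implies that $g$ preserves the axis of $h$ in this tree. With $J(x,y)=(y,x)$, the
consecutive edges of this axis are
\[
\ldots,\ \Tri,\ J\Tri,\ g_{\delta_1}\Tri,\ g_{\delta_1}J\Tri,\ g_{\delta_1}g_{\delta_2}\Tri,\ \ldots
\]
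Give the label $\deg(e)$ to each pair of adjacent edges $f\Tri$, $fe\Tri$ with $e\in\El\setminus\Tri$.
These labels are invariant under $\Aut(\bbA^2_\bfk)$, and along the axis they form the periodic
sequence $\delta_1,\delta_2,\delta_3,\delta_1,\ldots$. As the $\delta_i$ are distinct, $g$ acts on
the axis as a power of $h$. We may therefore assume that $g$ fixes the axis pointwise.

\emph{Step 3.} The maps $g$, $g'=g_{\delta_1}^{-1}gg_{\delta_1}$ and
$g''=g_{\delta_2}^{-1}g'g_{\delta_2}$ now fix the edges $\Tri$ and $J\Tri$. Hence each of them is of
the form $(\alpha x+\gamma,\beta y+\eta)$. If $g$ is written in this way and $P=P_{\delta_1}$, then
\[
g'(x,y)=\big(\beta x+\eta+\beta P(y)-P(\alpha y+\gamma),\ \alpha y+\gamma\big),
\]
so $\beta P(y)-P(\alpha y+\gamma)$ is constant. The coefficient of $y^{\delta_1-1}$ gives $\gamma=0$.
Then $\beta=\alpha^{\delta_1}=\alpha^{\delta_1-N}$, which gives $\alpha^N=1$ and $\beta=\alpha$. Thus
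$g'=(\alpha x+\eta,\alpha y)$, and the same computation for $g'$ gives $\eta=0$. So $g\in K$.
\end{proof}

\subsection{Overlaps of axes}
The next lemma is the WPD property. Lonjou proved it for the maps $(y,y^n-x)$ in \cite{Lon}; the
short argument below is in the spirit of \cite{SB}.

\begin{lem}\label{lem:wpd}
Let $h$ be admissible. For every $r>0$ there is an integer $n\geq1$ such that only finitely many
elements of $\Cr_2(\bfk)$ move both $\bfe_0$ and $h^{n}\bfe_0$ by at most $r$.
\end{lem}

\begin{proof}
Set $c=\dist(\bfe_0,\Ax(h))$ and $\Delta=\cosh(r+4c)$. Let $Z_n$ be the set of all $g$ such that
$\deg(h^{-j}gh^j)\leq\Delta$ for $|j|\leq n$. For the Zariski topology of $\Cr_2(\bfk)$, conjugations
are homeomorphisms, and the maps of degree $\leq\Delta$ form a closed Noetherian subspace
\cite[\S 2]{BF}. So the decreasing sequence $(Z_n)$ is stationary. An element of its intersection moves
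the points of $\Ax(h)$ by a bounded distance, hence lies in $E(h)$, and has degree $\leq\Delta$. By
Lemma~\ref{lem:stab}, $Z_n$ is finite for large $n$. Finally, displacement functions are convex, so
an element that moves $h^{-n}\bfe_0$ and $h^n\bfe_0$ by at most $r$ belongs to $Z_n$. Conjugate by
$h^n$ to conclude.
\end{proof}

\begin{lem}\label{lem:overlap}
Consider finitely many admissible maps, built from pairwise disjoint triples of primes. Let $\calL$
be the set of all translates of their axes under $\Cr_2(\bfk)$.
\begin{enumerate}
\item If $h\neq h'$ are two of these maps, then $\Ax(h')$ is not a translate of $\Ax(h)$, and
$E(h)\cap E(h')=K$.
\item For every $r>0$ there is $R(r)>0$ such that the $r$-neighborhoods of two distinct lines of $\calL$
intersect in a set of diameter less than $R(r)$.
\end{enumerate}
\end{lem}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:stab}, because $\lambda(h)$ and $\lambda(h')$ are
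coprime. For the second, we may assume that the two lines are $\Ax(h)$ and $\Ax(g)$, where $h$ is one of
our maps and $g$ is conjugate to one of them. Suppose that a very long segment $I$ of $\Ax(h)$ stays
within $2r$ of $\Ax(g)$. Translating by a power of $h$, we may assume that the middle of $I$ is close
to $\bfe_0$. For each $i\geq 0$, choose $j(i)\in\Z$ such that $g^{j(i)}$ translates along $I$ in the
same direction as $h^i$, and by the same length up to $\log\lambda(g)$. There is a constant $r'$,
depending only on $r$ and on our finite set of maps, such that $h^{-i}g^{j(i)}$ moves $\bfe_0$ and
$h^n\bfe_0$ by at most $r'$ as soon as $I$ is long enough with respect to $i$ and $n$. By
Lemma~\ref{lem:wpd}, two of these elements coincide once the length of $I$ exceeds a constant. Then
a non-trivial power of $h$ is a power of $g$, and the two lines are equal.
\end{proof}

By the first assertion, each line of $\calL$ is a translate of $\Ax(h)$ for exactly one of the chosen maps
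$h$. We call $h$ the {\bf type} of the line.

\section{One relation that implies many}\label{par:relation}

This section is purely algebraic. We use normal forms in amalgamated products and Britton's lemma
without further reference (see \cite[Chapter IV]{LS}). We set $[g,h]=ghg^{-1}h^{-1}$.

\subsection{One relation for each prime}
Let $N\geq 3$ be square-free and invertible in $\bfk$, and let $\calP$ be the set of its prime factors.
With $\zeta$ a primitive $N$-th root of unity, define
\[
a(x,y)=(\zeta x,y),\qquad \tau_t(x,y)=(x,ty),\qquad d=\tau_\zeta .
\]
Set $A=\langle a\rangle$ and $T_2=\{\tau_t\,;\,t\in\bfk^*\}$. For $p\in\calP$, the elements $a_p=a^{N/p}$
and $d_p=d^{N/p}$ have order $p$.

Let $Y$ be a finite set and let $V$ be the free product of $T_2$ with the free group on $Y$. For every
$p\in\calP$, choose an element $r_p\in V$ and an integer $e_p$ prime to $p$. Let $W$ be the quotient of
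$V$ by the relations
\begin{equation}\label{eq:system}
r_p\,d_p\,r_p^{-1}=d_p^{\,e_p}\qquad(p\in\calP).
\end{equation}
We attach to these data a torus extension $H$ of level $N$, with the following stable letters:
\begin{itemize}
\item the letters $y\in Y$, which commute with $a$;
\item a letter $z$, with $za_pz^{-1}=a_p^{\,e_p}$ for all $p\in\calP$;
\item for each $p\in\calP$ a letter $s_p$, with $s_pa_ps_p^{-1}=d_p$ and $s_pa_qs_p^{-1}=a_q$ for $q\neq p$.
\end{itemize}
Since $A$ is the product of the groups $\langle a_p\rangle$, each letter conjugates $a$ to an element
of $T$ of order $N$, as required. The group $H$ does not depend on the $r_p$. We view the $r_p$ as
elements of $H$, order $\calP$ arbitrarily, and set
\begin{equation}\label{eq:F}
F=z^{-1}\prod_{p\in\calP}s_p^{-1}r_ps_p\ \in H .
\end{equation}

\begin{lem}\label{lem:onerel}
Let $M$ be the normal closure of $F$ in $H$. If $T_2\to W$ is not injective, then $M\cap T\neq\{1\}$.
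If it is injective, then $M\cap T=\{1\}$ and $W$ embeds in $H/M$.
\end{lem}

\begin{proof}
Set $w_p=s_p^{-1}r_ps_p$ and $w=\prod_p w_p$. The relation $F=1$ eliminates the generator $z$, and the
relations that involved $z$ become $wa_pw^{-1}=a_p^{\,e_p}$. All elements of $V$ commute with $A$, so
$w_q$ commutes with $a_p$ when $q\neq p$. Hence these relations are equivalent to
$w_pa_pw_p^{-1}=a_p^{\,e_p}$, and conjugating by $s_p$ turns them into \eqref{eq:system}. This proves the
first assertion. If $T_2$ injects in $W$, the presentation we have obtained shows that $H/M$ is a multiple
HNN extension of $T*_{A\times T_2}(A\times W)$, with stable letters $s_p$. This proves the second.
\end{proof}

Elements of coprime orders have been used before to merge relators, notably in \cite{HLM}.

\subsection{Simulating a finitely presented group}
The difficulty with \eqref{eq:system} is that each prime can be used only once. To make many
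elements commute with the same element $v$, we let a cyclic group with many prime factors act
faithfully on $\langle v\rangle$. The last relation below is a switch, as in the Adian--Rabin
construction.

\begin{pro}\label{pro:encode}
Let $\calR\subset\Z$ be recursively enumerable and let $t_0\in\bfk^*$ have infinite order. There are data
$N$, $Y$, $(e_p)$, and words $r_p$ in the letters of $Y$ and in $d$, $\tau_{t_0}$, $\tau_t$, all
independent of $t\in\bfk^*$, such that the resulting groups $W=W_t$ satisfy the following.
\begin{enumerate}
\item If $t=t_0^\ell$ with $\ell\in\calR$, then $T_2\to W_t$ is not injective.
\item Otherwise $T_2\to W_t$ is injective, and $W_t$ contains a copy of every finitely generated,
recursively presented group.
\end{enumerate}
\end{pro}

\begin{proof}
\emph{Step 1: the group $Q$.} The recursively presented group
\[
\langle\, x_1,x_2,x_3\ \mid\ [x_1^\ell x_2x_1^{-\ell},x_3]=1\ \ (\ell\in\calR)\,\rangle
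\]
is the semidirect product of $\langle x_1\rangle$ with the right-angled Artin group generated by the
conjugates of $x_2$ and $x_3$ under $\langle x_1\rangle$. Therefore
\begin{equation}\label{eq:R}
[x_1^\ell x_2x_1^{-\ell},x_3]=1\quad\Longleftrightarrow\quad\ell\in\calR .
\end{equation}
Moreover the $x_i$ have infinite order, and $x_2,x_3\notin\langle x_1\rangle$. By the theorems of Higman
and of Baumslag, Dyer and Miller \cite{BDM}, there is a finitely presented acyclic group $Q_0$ that
contains every finitely generated, recursively presented group, and in particular the one above. Set
$Q=Q_0*\Z$. Complete $x_1,x_2,x_3$ by a generator of $\Z$ and by its products with generators of $Q_0$.
We get a finite presentation
\[
Q=\langle\, x_1,\ldots,x_n\mid R_1,\ldots,R_l\,\rangle
\]
in which all generators have infinite order.

\emph{Step 2: the relations.} In what follows $0\leq i\leq 2n$ and $0\leq j\leq l$. All primes that we
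choose are odd, pairwise distinct, and distinct from the characteristic. Choose primes $q_{ij}$ and
$q'_{ij}$, and set $m_i=\prod_jq_{ij}q'_{ij}$. By Dirichlet's theorem, choose primes $p_i\equiv1\bmod m_i$,
and integers $\varepsilon_i$ of multiplicative order $m_i$ modulo $p_i$. Choose one more prime $p_*$, and set
$N=p_*\prod_ip_im_i$. Let $Y$ consist of letters $y_*$, $y_i$, $y_i'$. In $V$, define
\[
b=y_*\,d_{p_*}\,y_*^{-1},\qquad v_i=y_i\,d_{p_i}\,y_i^{-1},\qquad c_i=y_i'\,d^{N/m_i}\,y_i'^{-1}.
\]
For a prime $q$ dividing $m_i$, the element $c_{i,q}=c_i^{m_i/q}$ is conjugate to $d_q$. Set
$X_i=v_{2i-1}v_{2i}$ for $1\leq i\leq n$, and
\[
\rho_0=X_1^{-1}\tau_{t_0},\qquad \rho_j=R_j(X_1,\ldots,X_n)\ \ (j\geq1),\qquad
U=[\tau_tX_2\tau_t^{-1},X_3].
\]
We impose the following relations; on the right we indicate the prime that each of them uses.
\begin{align}
c_i\,v_i\,c_i^{-1}&=v_i^{\,\varepsilon_i} && (p_i),\label{eq:r1}\\
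[\rho_j,\ c_{i,q_{ij}}]&=1 && (q_{ij}),\label{eq:r2}\\
[\rho_j,\ v_i\,c_{i,q'_{ij}}\,v_i^{-1}]&=1 && (q'_{ij}),\label{eq:r3}\\
[v_0,U]\;b\;[v_0,U]^{-1}&=b^{-1} && (p_*).\label{eq:r4}
\end{align}
Each relation says that some element of $V$ conjugates a conjugate of $d_p$ to a power of itself, so it
is conjugate to a relation of the form \eqref{eq:system}. Every prime factor of $N$ is used exactly once.
This defines $W_t$.

\emph{Step 3: the $\rho_j$ commute with the $v_i$ in $W_t$.} Fix $i$ and $j$, and write $v=v_i$,
$c=c_{i,q_{ij}}$, $c'=c_{i,q'_{ij}}$. The elements $c$ and $c'$ commute. By \eqref{eq:r1} they conjugate $v$
to $v^\eta$ and $v^{\eta'}$, where $\eta,\eta'\not\equiv1\bmod p_i$. Hence $vc'v^{-1}=v^{1-\eta'}c'$ and
\[
[c,\,vc'v^{-1}]=v^{(\eta-1)(1-\eta')}.
\]
This element generates $\langle v\rangle$, and $\rho_j$ commutes with it by \eqref{eq:r2} and \eqref{eq:r3}.

Let $L\subset W_t$ be the group generated by the $v_i$. We have shown that $\rho_1,\ldots,\rho_l$ are
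central in $L$. Since $\rho_0$ centralizes $L$, conjugation by $\tau_{t_0}$ coincides on $L$ with
conjugation by $X_1$.

\emph{Step 4: proof of (1).} Suppose $t=t_0^\ell$ with $\ell\in\calR$. By Step 3,
$U=[X_1^\ell X_2X_1^{-\ell},X_3]$ in $W_t$. By \eqref{eq:R}, this is a product of conjugates of the
$\rho_j^{\pm1}$, $j\geq 1$, by elements of $L$. So $U$ is central in $L$ and $[v_0,U]=1$. Then \eqref{eq:r4}
gives $b^2=1$. As $p_*$ is odd, $b$ and $d_{p_*}$ are trivial in $W_t$.

\emph{Step 5: proof of (2).} We construct a group in which all the relations hold. Start with the
amalgamated product of $Q$ and $T_2$ that identifies $x_1$ with $\tau_{t_0}$. In this group, the element
$u=[\tau_tx_2\tau_t^{-1},x_3]$ is not trivial: for $t\in\langle t_0\rangle$ this follows from \eqref{eq:R},
and otherwise $u$ is a reduced word of length $8$. Now perform the following operations.
\begin{itemize}
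\item For $1\leq i\leq n$, amalgamate with $\Z/p_{2i-1}*\Z/p_{2i}=\langle v_{2i-1}\rangle*\langle v_{2i}\rangle$
by identifying the elements of infinite order $x_i$ and $v_{2i-1}v_{2i}$.
\item Take the free product with $\Z/p_0=\langle v_0\rangle$. Since $u\neq1$, the commutator $[v_0,u]$ has
infinite order.
\item Amalgamate with $\langle b\rangle\rtimes\Z$, where $b$ has order $p_*$ and the generator of $\Z$ inverts
$b$, by identifying this generator with $[v_0,u]$.
\item For $0\leq i\leq 2n$, amalgamate over $\langle v_i\rangle$ with
$\langle v_i\rangle\rtimes\langle c_i\rangle$, where $c_i$ has order $m_i$ and acts as in \eqref{eq:r1}.
\item Add stable letters $y_*$, $y_i$, $y'_i$ that conjugate $d_{p_*}$, $d_{p_i}$, $d^{N/m_i}$ to $b$, $v_i$, $c_i$.
\end{itemize}
Each group embeds in the next one. The natural homomorphism from $V$ to the last group sends $X_i$ to $x_i$,
$U$ to $u$, and every $\rho_j$ to $1$. So it factors through $W_t$, and $T_2$ injects in $W_t$.

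This homomorphism maps the subgroup $\langle X_1,\ldots,X_n\rangle$ of $W_t$ onto $Q$. The kernel of this
restriction is normally generated by $\rho_1,\ldots,\rho_l$, so it is central by Step 3. The preimage of $Q_0$ is
thus a central extension of $Q_0$. It splits because $Q_0$ is acyclic. Hence $Q_0$ embeds in $W_t$.
\end{proof}

\section{Geometric group theory}\label{par:ggt}

We now prove Theorem~D. Let $H$ be a torus extension, as in \eqref{eq:H}. Every $x\in H$ can be written
\begin{equation}\label{eq:word}
x=b_0\,s_1^{\epsilon_1}\,b_1\cdots s_r^{\epsilon_r}\,b_r\qquad(b_i\in T,\ s_i\in S,\ \epsilon_i=\pm1),
\end{equation}
with no subword $sbs^{-1}$ with $b\in\langle\kappa_s\rangle$ and no subword $s^{-1}bs$ with
$b\in\langle\kappa'_s\rangle$. Such a word is {\bf reduced}, and $|x|=r$ is the {\bf length} of $x$.

\subsection{Dehn fillings}
We shall use the following result.

\begin{thm}[{\cite[Theorems 4.42 and 7.15(a)]{DGO}}]\label{thm:dgo}
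Let a group $G$ act by isometries on a Gromov hyperbolic geodesic space, let $o$ be a point of this
space, and let $H$ be a subgroup of $G$. Assume that
\begin{itemize}
\item[(i)] the orbit $Ho$ is quasi-convex;
\item[(ii)] for every $\epsilon>0$ there is $R>0$ such that, if the $\epsilon$-neighborhood of $gHo$ meets
$Ho$ in a set of diameter $\geq R$, then $g\in H$.
\end{itemize}
Then there is a constant $C$ with the following property. If $M$ is a normal subgroup of $H$ whose
non-trivial elements all move $o$ by more than $C$, then $H/M\to G/\nc{M}$ is injective.
\end{thm}

The action of $H$ is not required to be proper, and it will not be in our case. Indeed, Theorem 4.42 of
\cite{DGO} shows that $G$ is weakly hyperbolic relative to $H$, with a relative metric on $H$ that is bounded
below by a positive multiple of $\dist(o,xo)$; and Theorem 7.15 is stated for weakly relatively hyperbolic groups.

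\subsection{A first embedding}
The next argument adapts the construction of hyperbolically embedded free subgroups in
\cite[Theorem 6.14]{DGO}.

\begin{pro}\label{pro:embed}
There is an injective homomorphism $\iota\colon H\to\Cr_2(\bfk)$, equal to the identity on $T$ and sending the
stable letters to maps defined over the prime field, such that $\iota(H)$ satisfies (i) and (ii) for
$o=\bfe_0$, and $\dist(\bfe_0,\iota(x)\bfe_0)\geq|x|$ for all $x\in H$.
\end{pro}

\begin{proof}
\emph{Step 1: definition of $\iota$.} The group $\SL_2(\Z)$ of monomial maps normalizes $T$, and it acts
transitively on the elements of order $N$ in $T$, which lie in a subgroup isomorphic to $(\Z/N)^2$. For each
$s\in S$, choose monomial maps $\alpha_s$, $\beta_s$ with $\alpha_s\omega\alpha_s^{-1}=\kappa_s$ and
$\beta_s\omega\beta_s^{-1}=\kappa_s'$. Choose admissible maps $h_{s,1},h_{s,2},h_{s,3}$, for $s\in S$, built from
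pairwise disjoint triples of primes, and let $\calL$ be as in Lemma~\ref{lem:overlap}. For a large integer $m$, set
\[
\iota(s)=\beta_s\,h_{s,1}^m\,h_{s,2}^m\,h_{s,3}^m\,\alpha_s^{-1}.
\]
Admissible maps commute with $\omega$, so this defines a homomorphism. Let $c_0$ be an upper bound for the distances
from $\bfe_0$ to the lines $\Ax(h_{s,i})$ and to the points $\alpha_s\bfe_0$, $\beta_s\bfe_0$.

\emph{Step 2: reduced words give chains of lines.} Consider a reduced word \eqref{eq:word} with $r\geq1$. Its image is
\[
\iota(x)=u_0\,h_1^{\pm m}\,u_1\,h_2^{\pm m}\cdots h_{3r}^{\pm m}\,u_{3r},
\]
where each $h_i$ is one of our admissible maps. Each $u_i$ is a product of an element of $T$ and of at most two of the
maps $\alpha_s^{\pm1}$, $\beta_s^{\pm1}$, so it moves $\bfe_0$ by at most $2c_0$. Let $\pi_i$ be the prefix of this
product that ends with $u_i$. Set
\[
o_0=\bfe_0,\qquad o_i=\pi_i\bfe_0,\qquad L_i=\pi_{i-1}\Ax(h_i)\qquad(1\leq i\leq 3r).
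\]
Then $o_{i-1}$ and $o_i$ are within $3c_0$ of $L_i$, and $\dist(o_{i-1},o_i)\geq m\log2-4c_0$.

We claim that $L_i\neq L_{i+1}$. Otherwise $h_i=h_{i+1}$ and $u_i\in E(h_i)$. The equality $h_i=h_{i+1}$ only
occurs for a subword $sbs^{-1}$, where $u_i=\alpha_s^{-1}b\alpha_s$, or for a subword $s^{-1}bs$, where
$u_i=\beta_s^{-1}b\beta_s$. In both cases $u_i\in T$, and $u_i\notin K$ because the word is reduced. But
$E(h_i)\cap T=K$ by Lemma~\ref{lem:stab}. The claim is proved.

The segments $[o_i,o_{i-1}]$ and $[o_i,o_{i+1}]$ lie in the $3c_0$-neighborhoods of two distinct lines of $\calL$. By
Lemma~\ref{lem:overlap}, the Gromov product of $o_{i-1}$ and $o_{i+1}$ at $o_i$ is bounded independently of $m$, $x$ and
$i$. We can now apply the stability of local quasi-geodesics \cite[Chapter 3]{CDP}. There is a constant $c_1$,
independent of $m$ and $x$, such that for large $m$ the geodesic $[\bfe_0,\iota(x)\bfe_0]$ is divided into $3r$
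consecutive {\bf pieces}, the end points of the $i$-th piece being within $c_1$ of $o_{i-1}$ and $o_i$. By convexity, this
piece lies in the $(3c_0+c_1)$-neighborhood of $L_i$. We call $L_i$ the line of the piece.

Set $R_0=R(3c_0+c_1+1)$, and fix $m$ so large that all pieces have length at least $\max(2R_0,1)$. Then
$\dist(\bfe_0,\iota(x)\bfe_0)\geq|x|$, and $\iota$ is injective. Now that $m$ is fixed, the pieces have bounded length and
the points $o_i$ are at bounded distance from $\iota(H)\bfe_0$. This gives (i).

\emph{Step 3: proof of (ii).} Let $\sigma$ be a geodesic between two points of $\iota(H)\bfe_0$, and let $\sigma'$ be a
geodesic between two points of $g\iota(H)\bfe_0$ which are $\epsilon$-close to the ends of $\sigma$. By Step 2 and translation,
both geodesics are divided into pieces, each with its line. Remove from $\sigma$ an initial and a final segment, of length
depending only on $\epsilon$. Since we are in a real hyperbolic space, the remaining part is mapped isometrically into $\sigma'$
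by a map that moves points by at most $1$. We use this map as an identification. By the choice of $R_0$, a piece of $\sigma$
and a piece of $\sigma'$ that share a segment of length $R_0$ have the same line.

If $\sigma$ is long enough, the remaining part contains, far from its ends, a point $w$ at which two pieces meet whose lines
have types $h_{s,1}$ and $h_{s,2}$, for some $s\in S$. These two lines are distinct, so no piece of $\sigma'$ contains the
$R_0$-neighborhood of $w$. Thus two pieces of $\sigma'$ meet at a point $w'$ at distance less than $R_0$ from $w$. As pieces have
length $\geq 2R_0$, the two pieces at $w'$ have the same lines as the two pieces at $w$.

Consecutive lines of types $h_{s,1}$ and $h_{s,2}$ come from a single letter $s^{\pm1}$. For both signs, the lines at $w$ are
therefore $v\Ax(h_{s,1})$ and $v\Ax(h_{s,2})$ for some
\[
v\in\iota(H)\,\beta_s\,h_{s,1}^m .
\]
In the same way, the lines at $w'$ are $v'\Ax(h_{s,1})$ and $v'\Ax(h_{s,2})$ for some $v'\in g\,\iota(H)\,\beta_s\,h_{s,1}^m$. Hence
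$v^{-1}v'\in E(h_{s,1})\cap E(h_{s,2})=K$. The group $K$ commutes with $h_{s,1}$, and $\beta_sK\beta_s^{-1}\subset T$. It follows that
$g\in\iota(H)$.
\end{proof}

\subsection{Getting rid of short relations}
Theorem~\ref{thm:dgo} only applies to normal subgroups with no short element. We remove this restriction by a variant of
Baumslag's method of large powers. For each $s\in S$, add to $H$ two {\bf auxiliary} stable letters: a letter $s_-$ that commutes
with $\kappa'_s$, and a letter $s_+$ that commutes with $\kappa_s$. We get a torus extension $H^+\supset H$. For an auxiliary letter
$\theta$, let $K_\theta\subset T$ be the cyclic group it is required to centralize. For $n\in\Z$, the formula
\[
\Phi_n(s)=s_-^n\,s\,s_+^n\qquad(s\in S)
\]
defines an automorphism $\Phi_n$ of $H^+$ that fixes $T$ and the auxiliary letters. Its inverse is $\Phi_{-n}$.

Let $M$ be a normal subgroup of $H$ with $M\cap T=\{1\}$, and let $M^+$ be its normal closure in $H^+$. Since $T$ injects in $H/M$,
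the group $H^+/M^+$ is a multiple HNN extension of $H/M$, whose stable letters are the auxiliary letters.

\begin{lem}\label{lem:twist}
If $x\in H^+\setminus\{1\}$ and $n>|x|$, then $\Phi_n(x)\notin M^+$.
\end{lem}

\begin{proof}
Let $B\subset H^+$ be the group generated by $T$ and the auxiliary letters. Since $T$ injects in $H/M$, a reduced word in $B$ is still
reduced in $H^+/M^+$. This settles the case $x\in B$. Otherwise, group the letters of a reduced word for $x$ as
\[
x=g_0\,s_1^{\epsilon_1}\,g_1\cdots s_r^{\epsilon_r}\,g_r\qquad(r\geq1,\ g_i\in B,\ s_i\in S).
\]
Then $\Phi_n(x)=g_0'\,s_1^{\epsilon_1}\,g_1'\cdots s_r^{\epsilon_r}\,g_r'$. For $0<i<r$ we have $g_i'=\theta^{\pm n}g_i\theta'^{\pm n}$,
where $\theta$ is one of the auxiliary letters of $s_i$ and $\theta'$ is one of those of $s_{i+1}$.

We claim that $g_i'$ has a reduced expression whose first stable letter is $\theta^{\pm1}$ and whose last one is $\theta'^{\pm1}$. Write
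$g_i=\theta^\mu g\theta'^\nu$, with $|\mu|+|\nu|+|g|\leq|g_i|$ and with $|g|$ minimal under this condition. The exponents in
\[
g_i'=\theta^{\mu\pm n}\,g\,\theta'^{\nu\pm n}
\]
are not zero. By minimality, a reduced word for $g$ neither starts with an element of $K_\theta$ followed by $\theta^{\pm1}$, nor ends with
$\theta'^{\pm1}$ followed by an element of $K_{\theta'}$. So this expression of $g_i'$ is reduced, unless $\theta=\theta'$ and
$g\in K_\theta$. In that case $s_{i+1}^{\epsilon_{i+1}}=s_i^{-\epsilon_i}$, the two inserted powers cancel, and
$g_i'=g_i=g\theta^{\mu+\nu}$. Moreover $\mu+\nu\neq0$, because the word for $x$ is reduced. The claim follows. The one-sided version of this
argument applies to $g_0'$ and $g_r'$.

Concatenate these expressions. The auxiliary letters on the two sides of each $s_i^{\epsilon_i}$ are $(s_i)_-^{\pm1}$ and $(s_i)_+^{\pm1}$,
which are distinct stable letters of $H^+/M^+$. So we obtain a reduced word of positive length in $H^+/M^+$, and it is not trivial by
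Britton's lemma.
\end{proof}

\begin{proof}[Proof of Theorem D]
Apply Proposition~\ref{pro:embed} to $H^+$, and call $\iota^+$ the resulting embedding. Let $C$ be the constant of Theorem~\ref{thm:dgo} for
$\iota^+(H^+)$. Fix an integer $n>C$, and let $\iota$ be the restriction of $\iota^+\circ\Phi_{-n}$ to $H$. It is the identity on $T$, and it
sends the stable letters to maps defined over the prime field.

Let $M$ be a normal subgroup of $H$ with $M\cap T=\{1\}$, and set $M'=\Phi_{-n}(M^+)$. By Lemma~\ref{lem:twist}, the non-trivial elements of $M'$
have length at least $n$, so their images move $\bfe_0$ by more than $C$. Hence all the maps
\[
H/M\longrightarrow H^+/M^+\xrightarrow{\ \Phi_{-n}\ }H^+/M'\xrightarrow{\ \iota^+\ }\Cr_2(\bfk)/\nc{\iota^+(M')}
\]
are injective. Since $\nc{\iota^+(M')}=\nc{\iota(M)}$, the theorem is proved.
\end{proof}

\section{Conclusion}\label{par:conclusion}

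\subsection{Proof of Theorem A}
Apply Proposition~\ref{pro:encode} with $t_0=2$. Let $H$ be the associated torus extension, which does not depend on $t$, and let $F_t\in H$ be
the element \eqref{eq:F}. With $\iota$ given by Theorem~D, set
\[
f_t=\iota(F_t).
\]
This is a fixed word in $\tau_t$ and in finitely many maps defined over the field generated by $\zeta$. So the $f_t$ form an algebraic family of
bounded degree, defined over this field. Let $M_t$ be the normal closure of $F_t$ in $H$; then $\nc{\iota(M_t)}=\nc{f_t}$.

If $t=2^\ell$ with $\ell\in\calR$, then $M_t\cap T\neq\{1\}$ by Proposition~\ref{pro:encode} and Lemma~\ref{lem:onerel}. By
Lemma~\ref{lem:linear}, $\nc{f_t}=\Cr_2(\bfk)$. For all other values of $t$ we have $M_t\cap T=\{1\}$. Then $H/M_t$, and with it $T$ and $W_t$,
embeds in $\Cr_2(\bfk)/\nc{f_t}$ by Theorem~D. In particular $\nc{f_t}$ is proper.

For the last assertion, take a set $\calR$ which is not recursive. The formulas for $f_{2^\ell}$ can be computed from $\ell$, so an algorithm as in
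the statement would decide membership in $\calR$.\qed

\begin{rem}\label{rem:power}
The element $F_t$ is hyperbolic on the Bass--Serre tree of $H$, since the exponent sum of $z$ in $F_t$ is $-1$. Edge stabilizers are finite, so $F_t$
has the WPD property on this tree. By \cite[Theorem 5.3 and Proposition 6.34]{DGO}, there is $n\geq1$ such that all non-trivial elements of the normal
closure of $F_t^n$ in $H$ are hyperbolic. This normal closure meets $T$ trivially, so $f_t^n$ generates a proper normal subgroup of $\Cr_2(\bfk)$. Thus
every $f_t$ satisfies the equivalent conditions of \cite[Theorem A]{CGL}.
\end{rem}

\subsection{Arbitrary characteristic}\label{par:charp}
The proof of Theorem~A works without change in positive characteristic, with $2$ replaced by any $t_0\in\bfk^*$ of infinite order. The following statement
also covers the algebraic closures of finite fields.

\begin{thmAA}
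Let $\bfk$ be any algebraically closed field and let $\calR\subset\Z$ be recursively enumerable. There is a computable sequence $(f_\ell)_{\ell\in\Z}$ in
$\Cr_2(\bfk)$, with coefficients in a fixed finite extension of the prime field, such that $\nc{f_\ell}=\Cr_2(\bfk)$ if and only if $\ell\in\calR$. For
$\ell\notin\calR$, the quotient $\Cr_2(\bfk)/\nc{f_\ell}$ contains every finitely generated, recursively presented group.
\end{thmAA}

\begin{proof}
In the proof of Proposition~\ref{pro:encode}, omit $\rho_0$ and the index $j=0$, and set $U=[X_1^\ell X_2X_1^{-\ell},X_3]$. In Step 5, start from the free
product $Q*T_2$ and take $u=[x_1^\ell x_2x_1^{-\ell},x_3]$. The rest of that proof is unchanged, and we conclude as for Theorem~A.
\end{proof}

\subsection{Proof of Theorem B}
The first assertion follows from Theorem~A' with $\calR=\emptyset$. For the converse, let $g_1,\ldots,g_n$ be elements of $\Cr_2(\bfk)$. Together with $g$, they
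are defined over a finitely generated field, which is computable. Consider a word $w$ in the $g_i$ and an integer $r$. The sentence ``$w$ is a product of at most
$r$ conjugates of $g^{\pm1}$ by elements of degree at most $r$'' is a first order statement on $\bfk$, with parameters in this field. By elimination of
quantifiers, it is decidable. So the set of words $w$ that lie in $\nc{g}$ is recursively enumerable, and it gives a recursive presentation of the image of
$\langle g_1,\ldots,g_n\rangle$ in $\Cr_2(\bfk)/\nc{g}$.\qed

\subsection{Proof of Theorem C}
Let $\Gamma$ be a group with $|\Gamma|\leq|\bfk|$. Embed $\Gamma\times T_2$ in a simple group $\Sigma$ of cardinality $|\bfk|$; this is possible by the classical
argument of Higman, Neumann and Neumann (see \cite[\S IV.3]{LS}). Choose a bijection $\gamma\colon T_2\to\Sigma$. In $\Sigma*\langle y\rangle$, each of the families
\[
(\tau y\tau^{-1})_{\tau\in T_2}\qquad\text{and}\qquad(\gamma(\tau)y\tau^{-1})_{\tau\in T_2}
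\]
is a basis of a free subgroup, since no letter $y^{\pm1}$ cancels in a reduced word in one of these families. Let $\Omega$ be the HNN extension in which a letter $y'$
conjugates the first family to the second. In $\Omega$ we have
\begin{equation}\label{eq:gamma}
\gamma(\tau)=y'\,\tau y\tau^{-1}\,y'^{-1}\,\tau y^{-1},
\end{equation}
so $\Omega$ is generated by $T_2$, $y$ and $y'$.

Fix $N$, $a$ and $A$ as in Section~\ref{par:relation}, and let $H$ be the torus extension with two stable letters $y$, $y'$ that commute with $a$. It maps onto
$T*_{A\times T_2}(A\times\Omega)$, with a kernel $M$ that meets $T$ trivially. By Theorem~D, the group $\Omega$ embeds in $\Cr_2(\bfk)/\nc{\iota(M)}$. By
Lemma~\ref{lem:linear}, a normal subgroup of $\Cr_2(\bfk)$ is proper exactly when it does not contain $a$. So Zorn's lemma provides a maximal normal subgroup $G_\gamma$
containing $\iota(M)$. The group $T_2\subset\Sigma$ injects in the simple group $\Cr_2(\bfk)/G_\gamma$, again by Lemma~\ref{lem:linear}. As $\Sigma$ is simple, it injects
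too, and so does $\Gamma$.

Finally, $\iota$ does not depend on $\gamma$. By \eqref{eq:gamma}, the subgroup $G_\gamma$ therefore determines the set $\{\tau\in T_2\,;\,\gamma(\tau)=\tau\}$. This can be
any subset of $T_2$ whose complement has cardinality $|\bfk|$. We obtain $2^{|\bfk|}$ maximal normal subgroups, and there cannot be more because $\Cr_2(\bfk)$ has
cardinality $|\bfk|$.\qed

\subsection{Two remaining questions}
We have not estimated the degree $d$ in Theorem~A, and our construction makes it very large. It would be interesting to know in which degrees the problem is decidable.
Also, the transformations $f_t$ have infinite order. Whether a non-trivial element of finite order can generate a proper normal subgroup of $\Cr_2(\C)$ is asked in
\cite[Remark 3.5]{CGL}, and our methods do not answer this question.

\end{document}
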